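\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}
\title{Rigidity and the adjoint representation of Lie algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how far the cohomology of the adjoint representation controls the deformations of a Lie algebroid $A$ over a compact manifold. The vanishing of $H^2(A;\ad)$ does not imply rigidity, even for analytic Lie foliations with dense leaves. It does if $H^3(A;\ad)$ is Hausdorff and primitives of $2$-cocycles can be chosen with a loss of derivatives $k\mapsto\lambda k+d$, where $\lambda<2$. The Hausdorff condition cannot be dropped, and the bound on $\lambda$ is optimal. For Riemannian foliations the estimate is automatic.
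\end{abstract}

\section{Introduction}

A finite dimensional Lie algebra $\mathfrak g$ with $H^2(\mathfrak g;\mathfrak g)=0$ is rigid: all nearby brackets are isomorphic to the given one \cite{NR}. Lie algebroids include Lie algebras, foliations and infinitesimal actions, and they too have a deformation complex \cite{CM}. The main theorem of Arias Abad and Crainic \cite{AC} identifies its cohomology with $H^\bullet(A;\ad)$, where $\ad$ is the adjoint representation up to homotopy. Thus $H^2(A;\ad)$ classifies the deformations of $A$ to first order.

Our purpose is to pass from first order deformations to actual ones. Over a compact base, one would like to have
\begin{equation}\label{wish}
H^2(A;\ad)=0\quad\Longrightarrow\quad A\text{ is rigid.}
\end{equation}
We disprove this statement and prove a sharp substitute. Say that $A$ has a solution operator with loss $\lambda$ if every $2$-cocycle $v$ has a primitive, linear in $v$, whose $C^k$-norm is bounded by the $C^{\lambda k+d}$-norm of $v$ (Definition \ref{sol}).
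\begin{enumerate}
\item If $A$ has a solution operator with loss $\lambda<2$ and $H^3(A;\ad)$ is Hausdorff, then $A$ is rigid (Theorem \ref{rigid}). For Riemannian foliations it is enough that $H^2$ vanishes and $H^3$ is Hausdorff (Corollary \ref{riem}).
\item There is an analytic Lie foliation with dense leaves and $H^2=0$ which has a smooth deformation $\F_t$ such that no $\F_t$, $t\ne0$, is homeomorphic to it (Theorem \ref{fol}). So (\ref{wish}) fails, and the condition on $H^3$ is needed.
\item There is a non-rigid Lie algebroid with $H^0=H^1=H^2=0$, with all cohomology groups Hausdorff, and with a solution operator with loss $2$ (Theorem \ref{two}). So the bound on $\lambda$ cannot be improved.
\end{enumerate}
We do not know whether the vanishing of $H^2$ and $H^3$ together, or of all of $H^\bullet(A;\ad)$, implies rigidity in general.

Let us compare these results with earlier work. Crainic and Moerdijk \cite{CM} trivialize a family of algebroids whose deformation classes vanish smoothly along the whole family. Their vanishing conjecture for $H^2$ was proved in \cite{AS}. Rigidity under a hypothesis on the initial structure alone goes back to Hamilton's theorem on foliations \cite{H1} (see \cite[Appendix A.2]{Mc}), and Wang \cite{W} gave a version for general equations with symmetry. Both require tame homotopy operators, that is, $\lambda=1$ in two consecutive degrees. Theorem \ref{rigid} allows every $\lambda<2$ in the first degree and assumes no estimate in the second. The threshold $2$ is the one found by \L ojasiewicz and Zehnder \cite{LZ} for the inverse function theorem in Fr\'echet spaces.

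For group actions, the question whether $H^1(\Gamma;\X(X))=0$ implies local rigidity is due to Zimmer. Fisher announced a criterion of this kind for isometric actions \cite{F1}. In the form given in his survey \cite{F2} it includes a Hausdorff condition on $H^2(\Gamma;\X(X))$. Corollary \ref{riem} is an analogue for all Riemannian foliations, and our first example answers Zimmer's question negatively, already for isometric actions (Remark \ref{zimmer}). That example builds on the vanishing theorem of Lubotzky and Zimmer \cite{LuZ}, which Geudens and Zeiser \cite{GZ} used to produce infinitesimally rigid Lie foliations. Both of our examples encode equations as relations in a group, in the spirit of the Steinberg relations and of \cite{KM}. The second also uses formal holonomy along a singular leaf, as in \cite{FL}.

Section \ref{prelim} collects the background and Section \ref{sec-rigid} proves the rigidity theorem. The two examples occupy Sections \ref{sec-fol} and \ref{sec-two}, and the appendix contains some analytic tools.

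\section{Preliminaries}\label{prelim}

\subsection{The adjoint representation and deformations}

Throughout, $A$ is a Lie algebroid with anchor $\rho$ over a compact manifold $M$ without boundary. We write $\|\cdot\|_k$ for $C^k$-norms, rounding $k$ up if it is not an integer. A connection on $A$ realizes the complex computing $H^\bullet(A;\ad)$ as
\[
C^k=\Omega^k(A;A)\oplus\Omega^{k-1}(A;TM),\qquad \delta=\rho+\nabla^{\rm bas}+R^{\rm bas}_\nabla .
\]
By \cite{AC}, a vector bundle isomorphism identifies it with the deformation complex of \cite{CM}. The latter is a graded Lie algebra, with a shift in degree, whose bracket is a first order bilinear differential operator. Elements of $C^1$ are infinitesimal automorphisms of the vector bundle $A$. Lie algebroid structures on this bundle are the $m\in C^2$ with $[m,m]=0$, and $\delta=[m,\cdot\,]$ for the given structure $m$. A cohomology group is \emph{Hausdorff} if the coboundaries are closed in the $C^\infty$-topology.

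\begin{definition}\label{sol}
We call $A$ rigid if every Lie algebroid structure that is sufficiently $C^\infty$-close to $m$ is isomorphic to $m$.

A solution operator with loss $\lambda\geq1$ is a linear map $h:C^2\to C^1$ such that $\delta hv=v$ for all cocycles $v$ and, for some $d\ge0$,
\[
\|hv\|_k\le C_k\|v\|_{\lambda k+d}\qquad(v\in C^2,\ k\ge0).
\]
\end{definition}

The existence of $h$ includes the vanishing of $H^2(A;\ad)$.

Suppose that $\rho$ is injective on sections, and let $A$ act on $\mathcal Q=\X(M)/\rho\Gamma(A)$ by $[\rho(\alpha),\cdot\,]$. Reducing the $TM$-component of a cochain gives a surjective chain map
\[
\varpi:C^\bullet\to\Omega^{\bullet-1}(A;\mathcal Q).
\]
For $c\in C^k\cap\ker\varpi$ there is a unique $Jc\in\Omega^{k-1}(A;A)$ such that $c-\delta Jc$ has no $TM$-component. Up to sign, $Jc$ is $\rho^{-1}$ applied to the $TM$-component of $c$. A cocycle without $TM$-component is killed by $\rho$, hence is zero. So $\delta Jc=c$ for cocycles in $\ker\varpi$, and $\varpi$ is a quasi-isomorphism.

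For a foliation $\F$ with normal bundle $\nu$, this gives $H^k(\F;\ad)=H^{k-1}(\F;\nu)$. Let $\Gamma=\pi_1(B)$ act on a compact manifold $X$, with $B$ compact, and let $\F$ be the suspension foliation of $(\tilde B\times X)/\Gamma$. Then $\Omega(\F;\nu)$ consists of the equivariant $\X(X)$-valued forms on $\tilde B$. Integrating closed $1$-forms gives
\begin{equation}\label{susp}
H^2(\F;\ad)=H^1(\Gamma;\X(X)).
\end{equation}

\subsection{Kazhdan groups}\label{kazh}

Let $\Lambda$ be a group with property (T) and a finite generating set $\Sigma$. In every unitary representation $V$ we have $H^1(\Lambda;V)=0$, and
\[
\Delta=\sum_{s\in\Sigma}(s^{-1}-1)(s-1)
\]
has a bounded inverse on the orthogonal complement of $V^\Lambda$ \cite{BHV}.

We will use $SU(n,\Z[i,\frac15])$ for $n=3,4$, and $SO(7,\Z[\frac15])$. They are cocompact lattices in $SL_n(\mathbb Q_5)$ and in the split group $SO_7(\mathbb Q_5)$. These have rank at least two, so the lattices are finitely presented and have property (T) \cite{Mar,BHV}. They are dense in $SU(n)$ and $SO(7)$. Indeed, $(3+4i)/5$ has infinite order, and it gives a rotation in each coordinate plane and, in the unitary case, diagonal matrices generating a dense subgroup of a maximal torus.

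\begin{lemma}[cf.\ \cite{LuZ}]\label{luz}
If $\Lambda$ has property (T) and acts isometrically on a compact manifold $X$, then $H^1(\Lambda;\X(X))=0$.
\end{lemma}

\begin{proof}
A cocycle $z$ has a unique $L^2$-primitive $Y(z)$ orthogonal to the invariant fields. The operator $D=1+\nabla^*\nabla$ commutes with $\Lambda$, so $Y(z)=D^{-k}Y(D^kz)$ for all $k$. Hence $Y(z)$ is smooth.
\end{proof}

\section{Rigidity}\label{sec-rigid}

\subsection{The rigidity theorem}

The proof is a Nash--Moser iteration. It needs the quadratic estimate for the error only in the lowest norm, and there the open mapping theorem provides it.

\begin{theorem}\label{rigid}
If $A$ has a solution operator with loss $\lambda<2$ and $H^3(A;\ad)$ is Hausdorff, then $A$ is rigid.
\end{theorem}

\begin{proof}
The continuous map $1-\delta h$ vanishes on cocycles, and $\delta C^2$ is a Fr\'echet space. By the open mapping theorem there is $s\ge2$ with $\|v-\delta hv\|_0\le C\|\delta v\|_{s-1}$. We take $s$ so large that also $\|hv\|_2\le C\|v\|_s$. If $m+v$ is a Lie algebroid structure, then $\delta v=-\frac12[v,v]$, so
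\[
\|v-\delta hv\|_0\le C\|v\|_s^2 .
\]
Assume that $\|v\|_s$ is small. With the notation of Appendix \ref{est}, put $u=S_\theta hv$ and $m+v'=e^u(m+v)$. Since $[u,m]=-\delta u$,
\[
v'=v-\delta u+\int_0^1e^{tu}\bigl([u,v]-(1-t)[u,\delta u]\bigr)\,dt
=e^uv-\int_0^1e^{tu}\delta u\,dt .
\]
These two formulas and Lemma \ref{flow} give, for all $k\ge0$ and $l\ge1$,
\begin{align}
\|u\|_k&\le C_k\theta^k\|v\|_s,\label{e1}\\
\|v'\|_0&\le C\|v\|_s^2+C_l\theta^{1-l}\|v\|_{\lambda l+d},\label{e2}\\
\|v'\|_k&\le C_k\bigl(\|v\|_k+\theta^{k+1}\|v\|_s\bigr).\label{e3}
\end{align}

Choose $\kappa\in(\lambda,2)$, then $\varepsilon>0$ with $2(1-\varepsilon)>\kappa$, and then $\alpha$ with
\[
(2(1-\varepsilon)-\kappa)\alpha\ge4s+1 .
\]
Since $\lambda<\kappa$, we can choose $l$ such that $L=\lceil\lambda l+d\rceil$ satisfies
\[
L\ge s/\varepsilon,\qquad 1-l+(L+2)/\kappa\le-\kappa\alpha-1 .
\]
Put $\theta_n=\theta_0^{\kappa^n}$ for $n\ge-1$, with $\theta_0$ large. Starting from a structure $m+v_0$, define $u_n$ and $v_{n+1}$ by the step above with $\theta=\theta_n$. We claim that
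\begin{equation}\label{ind}
\|v_n\|_0\le\theta_n^{-\alpha},\qquad\|v_n\|_L\le\theta_{n-1}^{L+2}.
\end{equation}
This holds for $n=0$ if $\|v_0\|_L$ is small. If it holds for $n$, interpolation gives
\[
\|v_n\|_s^2\le C\theta_n^{-2(1-\varepsilon)\alpha+4s}\le C\theta_n^{-\kappa\alpha-1},
\]
so the next step is defined. By (\ref{e2}), $\|v_{n+1}\|_0\le C\theta_n^{-\kappa\alpha-1}$. By (\ref{e3}), $\|v_{n+1}\|_L\le C(\theta_{n-1}^{L+2}+\theta_n^{L+1})$. For large $\theta_0$ this proves (\ref{ind}) for $n+1$.

For each fixed $k$, (\ref{e3}) now gives $\|v_n\|_k=O(\theta_{n-1}^{k+2})$. Suppose that $\|v_n\|_0=O(\theta_n^{-\beta})$ with $\beta\ge\alpha$. The same computation, with a larger $l$ in (\ref{e2}), gives $\|v_{n+1}\|_0=O(\theta_n^{-\kappa\beta-1})$. So $\beta$ can be replaced by $\beta+1/\kappa$. It follows that $\|v_n\|_0$ decays faster than every power of $\theta_n$, and by interpolation so does each $\|v_n\|_k$.

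By (\ref{e1}), $\sum_n\|u_n\|_k<\infty$ for all $k$. By Lemma \ref{flow}, $e^{u_n}\cdots e^{u_0}$ converges to a vector bundle automorphism, and this carries $m+v_0$ to $m$.
\end{proof}

\subsection{The case of Riemannian foliations}

When $A$ has enough symmetries, the estimate comes for free.

\begin{proposition}\label{auto}
Assume that $A$ is a Riemannian foliation, or that the symbols of the derivations of $A$ span $TM$ at every point. If $H^2(A;\ad)=0$, then $A$ has a solution operator with loss $\lambda$ for every $\lambda>1$.
\end{proposition}

\begin{proof}
We first construct smoothing operators that commute with the differential. In the second case, choose derivations $D_1,\dots,D_N$ whose symbols span $TM$. For $a\in\R^N$ let $\Phi_a$ be the automorphism $\exp(\sum a_iD_i)$ of $A$. Let $\psi$ be a Schwartz function on $\R^N$ with integral one and all higher moments zero. Let $\chi$ be a cutoff function with small support, equal to $1$ near $0$. On $C^\bullet$, and also on $\Omega(A)$, the operators
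\[
T_\theta c=\int\theta^N\psi(\theta a)\chi(a)\,\Phi_ac\;da\qquad(\theta\ge1)
\]
commute with the differential. They satisfy
\begin{equation}\label{T}
\|c-T_\theta c\|_k\le C_l\theta^{k-l}\|c\|_l\quad(k\le l),\qquad
\|T_\theta c\|_k\le C_k\theta^{k+N}\|c\|_{L^2}.
\end{equation}
The first bound is Taylor's formula in $a$. For the second, $a\mapsto\Phi_a^{-1}(x)$ is a submersion to $M$ for small $a$, so $T_\theta$ has a smooth kernel of $C^k$-norm $O(\theta^{k+N})$.

For a Riemannian foliation $\F$ of codimension $r$, let $\hat\F$ be its lift to the transverse orthonormal frame bundle. This lift is transversely parallelizable \cite{Mo}, so the construction applies to $\Omega(\hat\F)$. The complex $\Omega(\F;\nu)$ is the $O(r)$-invariant part of $\Omega(\hat\F)\otimes\R^r$. Composing with the average over $O(r)$ gives operators on $\Omega(\F;\nu)$ with the same properties.

We now solve $\delta u=v$, working in $C^\bullet$ or in $\Omega^{\bullet-1}(\F;\nu)$. By the open mapping theorem, there is $e$ such that every cocycle $v$ has a primitive with $\|u\|_{L^2}\le C\|v\|_{H^e}$. Let $h_0v$ be the distributional primitive of least $L^2$-norm. It is linear in $v$, and orthogonal projection extends it to a bounded operator $h_0:H^e\to L^2$. Put $\theta_j=2^{\lambda^j}$ and
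\[
v_0=v,\qquad v_{j+1}=v_j-T_{\theta_j}v_j,\qquad hv=\sum_{j\ge0}T_{\theta_j}h_0v_j .
\]
By (\ref{T}), $\|v_j\|_e\le C_l^j\theta_{j-1}^{e-l}\|v\|_l$ for $j\geq1$ and $l\ge e$. Hence $\|hv\|_k\le C\|v\|_l$ whenever $l>\lambda(k+N)+e$. If $v$ is a cocycle then so is each $v_j$, and $\delta hv=\sum T_{\theta_j}v_j=v$.

In the foliated case it remains to return to $C^\bullet$. If $\iota$ is a vector bundle splitting of $\varpi$, the required operator is
\[
v\mapsto\iota h\varpi v+J(1-\iota\varpi)(v-\delta\iota h\varpi v).\qedhere
\]
\end{proof}

\begin{corollary}\label{riem}
For $A$ as in Proposition \ref{auto}, if $H^2(A;\ad)=0$ and $H^3(A;\ad)$ is Hausdorff, then $A$ is rigid.
\end{corollary}

\section{An infinitesimally rigid foliation which is not rigid}\label{sec-fol}

In this section we disprove (\ref{wish}).

\begin{theorem}\label{fol}
There is a smooth family $(\F_t)_{t\in\R}$ of foliations of a compact manifold such that:
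\begin{enumerate}
\item $\F_0$ is an analytic Lie foliation with dense leaves, modelled on $\mathfrak{su}(4)\oplus\mathfrak{su}(4)$, and $H^2(\F_0;\ad)=H^1(\F_0;\nu)=0$.
\item For $t\ne0$, no homeomorphism carries $\F_t$ to $\F_0$.
\end{enumerate}
\end{theorem}

By Proposition \ref{auto}, $\F_0$ has solution operators with every loss $\lambda>1$. So the only hypothesis of Theorem \ref{rigid} that fails is the one on $H^3$.

\subsection{A system of equations with small solutions}

Let $G=SU(4)$, let $H=SU(3)$ be the stabilizer of $e_1$, and let $\Lambda=SU(4,\Z[i,\frac15])$. The group $G$ acts on $C^\infty(G)$ by left translations. In any representation, $P_G$ and $P_H$ denote the averages over $G$ and $H$. Let $g\in\Lambda$ be a rotation of the $(e_1,e_2)$-plane with cosine $\eta=3/5$. For $k\ge1$, let $\phi_k\in C^\infty(G)$ be the real part of $x\mapsto x_{11}^k$, normalized in $L^2$. Each $C^r$-norm of $\phi_k$ grows polynomially in $k$.

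\begin{lemma}\label{small}
In every unitary representation $V$ of $G$, the operator $P_Hg$ is injective on $V^H$. Moreover, $\phi_k$ is $H$-invariant and $P_Hg\phi_k=\eta^k\phi_k$.
\end{lemma}

\begin{proof}
We may assume that $V$ is irreducible and $V^H\neq0$. Then $V$ occurs in $L^2(S^7)$, so it is the space of harmonic polynomials of some bidegree $(p,q)$ in $z=(z_1,z')\in\mathbb C\oplus\mathbb C^3$ \cite[Chapter 12]{Ru}. An $H$-invariant element has the form
\[
Z=\sum_jc_jz_1^{p-j}\bar z_1^{q-j}|z'|^{2j}.
\]
It is harmonic if and only if $(p-j)(q-j)c_j+(j+1)(j+3)c_{j+1}=0$. So $V^H$ is a line. Evaluating at $e_1$, we find that $P_Hg$ acts on it by
\[
\frac{Z(g^{-1}e_1)}{Z(e_1)}=\eta^{p+q}\sum_{j\ge0}(-1)^j\binom pj\binom qj\binom{j+2}{2}^{-1}\Bigl(\frac{16}{9}\Bigr)^j .
\]
The term $j=0$ of the sum is $1$. All other terms have positive $2$-adic valuation, since $\binom{j+2}2<16^j$. So the sum is not zero. The cases $(k,0)$ and $(0,k)$ give the last assertion.
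\end{proof}

The eigenvalues $\eta^k$ are non-zero but decay faster than every power of the frequency. This lets quadratic terms create small solutions.

\begin{proposition}\label{system}
There is a finite system of equations $\ell_\nu(f)=Q_\nu(f)$ in unknowns $f_1,\dots,f_r$, where $\ell_\nu$ is linear with coefficients in $\Z\Lambda$ and $Q_\nu$ is a possibly empty sum of products $f_if_j$, such that:
\begin{enumerate}
\item In every unitary representation of $G$, the equations $\ell_\nu(f)=0$ have only the zero solution.
\item There is a smooth path of solutions $f^t\in C^\infty(G)^r$ with $f^0=0$ and $f^t\ne0$ for $t\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first express averages by linear equations. Let $L$ be $G$ or $H$, and fix a finite presentation of $\Lambda\cap L$ with generating set $\Sigma$. Consider the following conditions on $v$, $y$ and $(z_s)_{s\in\Sigma}$:
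\begin{equation}\label{proj}
sy=y\ \ (s\in\Sigma),\qquad s\mapsto z_s\text{ extends to a cocycle},\qquad v=y+\sum_s(s^{-1}-1)z_s .
\end{equation}
The middle condition is one equation over $\Z\Lambda$ for each relator. In a unitary representation it says that $z_s=(s-1)x$ for some $x$, by Subsection \ref{kazh}. So for given $v$ there is exactly one solution:
\[
y=P_Lv,\qquad z_s=(s-1)\Delta^{-1}(v-P_Lv).
\]
These operators are bounded on $L^2(G)$ and commute with the bi-invariant Laplacian. Hence they are continuous on $C^\infty(G)$.

Now take unknowns $u_{pj}$, $w_p$, $c_p$, for $p\in\{0,1\}$ and $j\in\{0,1,2\}$, and the equations
\begin{equation}\label{sys}
u_{pj}=P_Hu_{pj},\qquad P_Hgu_{pj}=c_pu_{pj},\qquad w_p=u_{0p}u_{02}+u_{1p}u_{12},\qquad c_p=P_Gw_p .
\end{equation}
Replace each expression $P_Lv$ by a new unknown $y$, with its own copy of (\ref{proj}). The resulting system has the required form. Its linear part forces $w_p=c_p=0$, and $u_{pj}=0$ by Lemma \ref{small}. The auxiliary unknowns then vanish by uniqueness. This proves (1).

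For (2), choose smooth functions $\chi$ and $\beta$ on $\R$ such that $\chi$ is supported in $[-\frac23,\frac23]$, $\beta$ vanishes on this interval, and
\[
\sum_{k\in\Z}\chi(s-k)^2=1,\qquad\beta(s+2)=\beta(s)+2 .
\]
For $s\ge2$ put
\[
\Phi_p=\sum_{k\equiv p\ (2)}\chi(s-k)\phi_k,\qquad c_p=\eta^{\beta(s-p)+p}.
\]
The sum has at most one non-zero term, and if this has index $k$ then $c_p=\eta^k$. So $P_Hg\Phi_p=c_p\Phi_p$ and $P_G(\Phi_0^2+\Phi_1^2)=1$. Therefore
\[
u_{p2}=\eta^{s/2}\Phi_p,\qquad u_{pj}=\eta^{-s/2}c_j\Phi_p\ \ (j=0,1),\qquad w_p=c_p(\Phi_0^2+\Phi_1^2)
\]
is a non-zero solution of (\ref{sys}). Each of its $s$-derivatives is $O(s^C\eta^{s/2})$ in each $C^r$-norm, and the same holds for the auxiliary unknowns. Setting $s=2+t^{-2}$ gives a path which extends smoothly by $0$ at $t=0$.
\end{proof}

\subsection{The group and the foliation}

Let $X=G\times G$, with $\Lambda\times\Lambda$ acting by left translations. By the Iwasawa decomposition, the action of $G$ on the second factor extends to an analytic action of $SL_4(\mathbb C)$, in which the upper unitriangular matrices fix $1$. Write $e_{ij}(r)$ for the elementary matrices. For $f\in C^\infty(G)$ define a diffeomorphism of $X$ by
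\[
\epsilon(f)(x,y)=\bigl(x,\,e_{12}(f(x))\cdot y\bigr).
\]
Let $\sigma,\sigma'\in1\times\Lambda$ be even permutation matrices taking the pair $(1,2)$ to $(1,3)$ and $(3,2)$, respectively. Since $[e_{13}(r),e_{32}(r')]=e_{12}(rr')$, we have, for $\gamma\in\Lambda\times1$,
\begin{equation}\label{stein}
\begin{gathered}
\epsilon(f)\epsilon(f')=\epsilon(f+f'),\qquad\gamma\epsilon(f)\gamma^{-1}=\epsilon(\gamma f),\\
[\sigma\epsilon(f)\sigma^{-1},\sigma'\epsilon(f')\sigma'^{-1}]=\epsilon(ff').
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{fol}]
Define a finitely presented group $\Gamma$ by adjoining generators $b_1,\dots,b_r$ to $\Lambda\times\Lambda$. For each equation $\sum n\,\gamma f_i=\sum f_jf_{j'}$ of Proposition \ref{system}, impose the relation
\[
\prod(\gamma b_i\gamma^{-1})^{n}=\prod[\sigma b_j\sigma^{-1},\sigma'b_{j'}\sigma'^{-1}],
\]
with the factors in any fixed order and $\gamma\in\Lambda\times1$. By (\ref{stein}), $b_i\mapsto\epsilon(f_i^t)$ defines a smooth family of actions $\pi_t$ of $\Gamma$ on $X$.

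Under $\pi_0$ the $b_i$ act trivially. Let $z:\Gamma\to\X(X)$ be a cocycle for $\pi_0$. By Lemma \ref{luz}, we may assume that it vanishes on $\Lambda\times\Lambda$. On the normal closure of the $b_i$ it is an equivariant homomorphism, so it kills the commutators in the relations. Hence the fields $z(b_i)$ satisfy the equations $\ell_\nu=0$. Square integrable vector fields on $X$ form a unitary representation of $G\times1$, so $z(b_i)=0$ for all $i$. Thus $H^1(\Gamma;\X(X))=0$.

Choose a closed analytic $4$-manifold $B$ with fundamental group $\Gamma$. The suspensions of the $\pi_t$ form a fibre bundle over $B\times\R$. Trivializing it along $\R$ gives a smooth family of foliations $\F_t$ on one compact manifold. They are transverse to the fibres over $B$, so they are also Lie algebroid structures on the pull-back of $TB$.

The action $\pi_0$ is by left translations, through a dense subgroup of $G\times G$. Together with (\ref{susp}), this proves (1). It also shows that all leaves of $\F_0$ have trivial holonomy.

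For $t\ne0$ choose $i$ and $x$ with $f^t_i(x)\ne0$. The matrix $e_{12}(f_i^t(x))$ fixes $1\in G$. It acts non-trivially on $G$, because it normally generates $SL_4(\mathbb C)$. By analyticity its germ at $1$ is non-trivial. So $\pi_t(b_i)$ has a non-trivial germ at its fixed point $(x,1)$, and $\F_t$ has a leaf with non-trivial holonomy. This property is invariant under homeomorphisms, which proves (2).
\end{proof}

\begin{remark}\label{zimmer}
The action $\pi_0$ is an isometric action of a finitely presented group with $H^1(\Gamma;\X(X))=0$. It is not locally rigid: for $t\ne0$, $\pi_t$ is not even topologically conjugate to $\pi_0$.
\end{remark}

\section{The optimal loss of derivatives}\label{sec-two}

We now show that Theorem \ref{rigid} fails for $\lambda=2$.

\begin{theorem}\label{two}
There is a Lie algebroid $A$ over a compact manifold such that:
\begin{enumerate}
\item $H^k(A;\ad)$ is zero for $k\le2$ and Hausdorff for all $k$.
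\item $A$ has a solution operator with loss $2$.
\item $A$ is a $C^\infty$-limit of Lie algebroids $A_n$ with $H^2(A_n;\ad)\ne0$. In particular, $A$ is not rigid.
\end{enumerate}
\end{theorem}

The model is the equation $f(w^2)=f(w)^2$ for formal power series. Its linearization at $0$ is injective, with an inverse that halves the order of vanishing. Yet its solutions $w^n$ tend to $0$.

\subsection{Lie algebroids with prescribed formal holonomy}

Write $(x,y)$ for points of $\R^7=\R^3\oplus\mathbb H$, and put $q=|x|^2+|y|^2$. Let $\widehat G$ be the group of formal diffeomorphisms at $0$ that multiply $q$ by a constant. Let $B$ be a closed manifold with fundamental group $\Gamma$, and let $\pi:\Gamma\to\widehat G$ be a homomorphism.

The linear part $\pi_1$ of $\pi$ defines a flat conformal vector bundle $V\to B$. Let $M=S(V\oplus\R)$ be its fibrewise one-point compactification. We also write $q$ for a smooth function on $M$ which is a metric in the conformal class near the zero section $B$, and is positive off $B$.

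Let $U\subset\widehat G$ consist of the elements with trivial linear part. There is a smooth map $\theta:\tilde B\to U$ with
\[
\theta(\gamma b)=\pi(\gamma)\theta(b)\pi_1(\gamma)^{-1}.
\]
It is constructed order by order, each step being the choice of a section of an affine bundle over $B$. It identifies the formal neighbourhood of $B$ in $V$ with the flat formal bundle defined by $\pi$. By Borel's theorem, the resulting formal flat connection is the Taylor series of an Ehresmann connection on $M\to B$.

By Lemma \ref{div}, the curvature of this connection and the horizontal derivatives of $q$ are divisible by $q$. Hence the map
\[
\rho(\xi,Y)=\mathrm{hor}(\xi)+qY,
\]
defined on the sum of the pull-back of $TB$ and the vertical bundle, is injective on sections, with image closed under the bracket. It is therefore the anchor of a Lie algebroid $A_\pi$.

\begin{lemma}\label{conv}
If $\pi^n$ agrees with $\pi$ up to an order tending to infinity, the choices can be made so that $A_{\pi^n}\to A_\pi$ in $C^\infty$.
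\end{lemma}

\begin{proof}
The maps $\theta$ can be chosen to agree to the same orders. The formal connections then agree to orders tending to infinity. Realize their differences by smooth forms, and cut these off close enough to $B$. Then the Ehresmann connections converge, and so do the anchors. The brackets $\rho^{-1}[\rho(\cdot),\rho(\cdot)]$ converge by Lemma \ref{div}.
\end{proof}

Let $W$ be the space of formal vector fields on $\R^7$ modulo $q$, a free module over $\R[[x,y]]/(q)$. Let $K^\bullet$ be the complex of the formal Lie algebroid with frame $q\partial_1,\dots,q\partial_7$, with values in $W$. Then $K^0=W$. Identifying $q\partial_i$ with $\partial_i$, we have
\[
K^1=\mathrm{End}(W),\qquad dY=-Y(q)\,\id\quad(Y\in W).
\]
An element of $\widehat G$ that multiplies $q$ by $c$ acts on $K^1$ by $c$ times conjugation.

By Lemma \ref{div}, $\mathcal Q$ consists of the formal vertical vector fields along $B$ modulo $q$. In flat formal charts, $A_\pi$ is the product of $TB$ with the formal algebroid above. So the target of $\varpi$ is the total complex
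\[
\widehat C=\Omega(B;K)
\]
of forms with values in a complex of local systems, and $H^k(A_\pi;\ad)=H^{k-1}(\widehat C)$.

Let $F_N$ denote the subcomplex of elements whose coefficients vanish to order at least $N$, with $F_\infty=0$. Integration on $\tilde B$ gives the usual description in low degrees. The group $H^0(\widehat C/F_N)$ is contained in $(W/F_N)^\Gamma$. The group $H^1(\widehat C/F_N)$ consists of pairs $(z,\omega)$, where $z:\Gamma\to W/F_N$ is a cocycle, $\omega\in K^1/F_N$ is closed, and
\begin{equation}\label{pair}
\gamma\omega-\omega=dz(\gamma),
\end{equation}
modulo the pairs $(\gamma\mapsto\gamma Y-Y,\ dY)$.

\subsection{The group}

Let $\fm$ be the maximal ideal of $\R[[x]]$. For $s\in\mathbb H[[x]]$ with $|s|=1$, put
\[
\langle s\rangle(x,y)=(x,y\,\overline{s(x)}).
\]
This is a homomorphism to $\widehat G$. For $f\in\fm$ we now write $\epsilon(f)=\langle e^{f\bi}\rangle$. We denote by $I$ the vector field generating the rotations $\langle e^{r\bi}\rangle$, and by $E$ the Euler field of $\R^7$.

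Commutators provide an approximate multiplication. The equation
\begin{equation}\label{euler}
[e^{f\bi},e^{g\bj}]=e^{\alpha\bi}e^{\beta\bj}e^{\mu\bk}
\end{equation}
defines analytic functions $\alpha,\beta,\mu$ of $(f,g)$ near $0$, all divisible by $fg$. Differentiating it gives
\[
\mu(f,g)=2fg\,(1+O(f,g)),\qquad\partial_g\mu(f,0)=\sin2f .
\]
Put $\psi(w)=\mu(w,w)=2w^2+O(w^3)$.

Let $\Lambda'=SO(7,\Z[\frac15])$. Besides $\langle\bi\rangle$ and $\langle\bj\rangle$, we use the following elements of $\Lambda'$:
\begin{itemize}
\item the left multiplications $l_1,l_2$ of $y$ by $(3+4\bi)/5$ and $(3+4\bj)/5$, which generate a dense subgroup of $Sp(1)$;
\item the automorphism $\varsigma$ of $\mathbb H$ with $\bi\mapsto\bj\mapsto\bk$, acting on $y$;
\item a rotation $\varrho$ of the $(x_2,x_3)$-plane with cosine $3/5$;
\item the cyclic permutation $\tau$ of the $x_i$ with $\tau x_1=x_2$.
\end{itemize}
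Let $t$ be the dilation by $1/2$, so that $(tf)(x)=f(2x)$. For $\gamma=\varrho,\tau,t$ we have $\gamma\epsilon(f)\gamma^{-1}=\epsilon(\gamma f)$. Consider the following system in $a,p,f,g,u,u'\in\fm$:
\begin{equation}\label{sys2}
\begin{gathered}
\varrho a=a,\qquad\varrho f=f,\qquad\varrho g=g,\qquad ta=2a,\qquad p=a-\mu(\tau a,\tau a),\\
f=\mu(\tau f,\tau f)+\mu(p,u),\qquad g=\mu(\tau f,\tau g)+\mu(p,u').
\end{gathered}
\end{equation}
For each occurrence of $\mu$, introduce three more unknowns $\alpha,\beta,\mu$, subject to (\ref{euler}). The other equations then become linear.

Let $\Gamma$ be generated by $\Lambda'\times\langle t\rangle$ and one element $b_v$ for each unknown $v$, with these relations:
\begin{enumerate}
\item[(a)] Each $b_v$ commutes with $l_1$, $l_2$, $\langle\bi\rangle$, and $\langle\bj\rangle b_v\langle\bj\rangle^{-1}=b_v^{-1}$.
\item[(b)] Each linear equation holds, written multiplicatively with $\gamma v$ read as $\gamma b_v\gamma^{-1}$.
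\item[(c)] Each copy of (\ref{euler}) holds, with $e^{v\bi}$, $e^{v\bj}$, $e^{v\bk}$ read as $b_v$, $\varsigma b_v\varsigma^{-1}$, $\varsigma^2b_v\varsigma^{-2}$.
\end{enumerate}
This group is finitely presented, and we fix $B$ with fundamental group $\Gamma$. Every solution of (\ref{sys2}) gives a homomorphism $\Gamma\to\widehat G$ with $b_v\mapsto\epsilon(v)$. Let $\pi$ come from the solution
\[
a=x_1,\qquad p=x_1-\psi(x_2),\qquad f=g=u=u'=0,
\]
and put $A=A_\pi$.

\begin{lemma}\label{jets}
For this $\pi$ and $3\le N<\infty$, we have $(W/F_N)^\Gamma=0$, and the map $H^1(\widehat C/F_{2N+1})\to H^1(\widehat C/F_N)$ is zero.
\end{lemma}

\begin{proof}
Modulo $q$, the $SO(7)$-invariant vector fields are the multiples of $E$. The invariant endomorphisms are the linear combinations of $\id$ and $dq\otimes E$. By density, these are also the $\Lambda'$-invariants in the truncations. Since $b_aE-E=\pm x_1I$, the first assertion follows.

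Let $(z,\omega)$ represent a class modulo $F_{2N+1}$. By property (T), we may assume that $z$ vanishes on $\Lambda'$. Then $\omega=c_1\id+c_2\,dq\otimes E$ with constant $c_1,c_2$. For $\gamma=t$, the constant term of (\ref{pair}) gives $c_1=0$. For $\gamma=b_a$, it says that the traceless endomorphism $c_2x_1\,dq\otimes I$ is a multiple of $\id$. So $c_2=0$ and $\omega=0$. Since $t$ commutes with $\Lambda'$, we also have $z(t)=cE$ for a constant $c$.

Next consider $Y=z(b_v)$. By (a), it is $Sp(1)$-invariant. Invariant fields are sums of terms $a_l\partial_{x_l}$ and $yw$, where the $a_l$ are real and $w$ is quaternionic, and they depend only on $x$ and $|y|^2$. Modulo $q$ we may eliminate $|y|^2$. Invariance under $\langle\bi\rangle$ then gives
\[
Y=Y_0+\dot v(x)I,\qquad Y_0=\sum a_l(x)\partial_{x_l}+w_0(x)y,
\]
with $w_0$ real. The last relation in (a) reads $\langle\bj\rangle Y+b_v^{-1}Y=0$. Both $\langle\bj\rangle Y$ and $b_v^{-1}Y$ equal $Y_0$ plus a multiple of $I$, so $Y_0=0$. Thus $z(b_v)=\dot vI$, with $\dot v\in\R[[x]]/\fm^{2N}$.

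The relations (b) and (c) now say that the $\dot v$ satisfy the linearized system modulo $\fm^{2N}$, with one extra term coming from $z(t)$:
\[
\dot a(2x)-2\dot a(x)=\pm2cx_1 .
\]
This forces $c=0$ and $\dot a$ to be linear. By $\varrho$-invariance, $\dot a$ is a multiple of $x_1$. Subtracting the coboundary of a multiple of $E$, we get $\dot a=0$, and hence $\dot p=0$. The remaining equations are
\[
\dot f=\sin(2p)\,\dot u,\qquad\dot g=\sin(2p)\,\dot u'\pmod{\fm^{2N}}.
\]
By $\varrho$-invariance, $\dot f=P(x_1,x_2^2+x_3^2)$ for a polynomial $P$. Substituting $x_1=\psi(x_2)$ gives
\[
P(\psi(x_2),x_2^2+x_3^2)\in\fm^{2N}.
\]
The quadratic forms $2x_2^2$ and $x_2^2+x_3^2$ are algebraically independent. So the left side has exactly twice the order of $P$. Therefore $\dot f\in\fm^N$ and $\dot u\in\fm^{N-1}$, and the same argument applies to $\dot g$ and $\dot u'$.

The linearization of (\ref{euler}) determines the auxiliary unknowns from these, so they too lie in $\fm^{N-1}$. Since $I$ has order one, $z$ vanishes modulo $F_N$.
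\end{proof}

\subsection{Cohomology and non-rigidity}

\begin{proof}[Proof of Theorem \ref{two}]
We begin by reducing $\widehat C$ to a smaller complex. Using $\theta$, write $\widehat C=\prod_j\widehat C_j$ according to the polynomial degree in $V$. Each $\widehat C_j$ consists of forms on $B$ with values in a flat bundle of finite rank. The differential is the sum of the de Rham differential and a $C^\infty(B)$-linear operator that increases $j$.

Hodge theory retracts each $\widehat C_j$ onto its finite dimensional cohomology $\cH_j$, by operators that are bounded in every $C^i(B)$-norm. The homological perturbation lemma \cite{Cr} then gives a homotopy equivalence between $\widehat C$ and a complex $\cH=\prod_j\cH_j$. The maps and homotopies preserve the $F_N$. They are bounded for the norms $|\cdot|_N$ of Appendix \ref{taylor}, because their series are finite modulo each $F_N$.

A continuous linear map between products of finite dimensional spaces has closed image. So $\cH$ has Hausdorff cohomology. It receives a continuous quasi-isomorphism from $C^{\bullet+1}$, so all the $H^k(A;\ad)$ are Hausdorff.

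Next we construct homotopy operators. Say that a linear functional has level $N$ if it vanishes on $F_N$. Lemma \ref{jets} holds for $\cH$, so $d$ is injective on $\cH^0/F_N$ for $N\ge3$. Hence each coordinate of level $N$ on $\cH^0$ has the form $\xi\circ d$, with $\xi$ of level $N$. These functionals $\xi$ define a map $h_1:\cH^1\to\cH^0$ with $h_1d=1$ and $h_1F_N\subset F_N$ for $N\ge3$.

If $s\in\cH^1$ and $ds\in F_{2N+1}$, then $s\in d\cH^0+F_N$ by Lemma \ref{jets}. So $(1-dh_1)s\in F_N$. Hence each coordinate of level $N$ of $1-dh_1$ has the form $\xi\circ d$, with $\xi$ of level $2N+1$. These functionals define $h_2:\cH^2\to\cH^1$ with $dh_1+h_2d=1$.

In particular $H^0(\cH)=H^1(\cH)=0$. As $\rho$ is injective on sections, we also have $H^0(A;\ad)=0$. This proves (1).

Transferring back to $\widehat C$, we obtain operators with
\[
d\hat h_1+\hat h_2d=1\ \text{ on }\widehat C^1,\qquad|\hat h_is|_N\le C_N|s|_{2N+c}.
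\]
On Taylor series, $\varpi$ has a degree preserving, $C^\infty(B)$-linear right inverse, given by harmonic representatives modulo $q$. So Lemma \ref{lift} gives operators $\tilde h_i:C^{i+1}\to C^i$ with
\[
\varpi\tilde h_i=\hat h_i\varpi,\qquad\|\tilde h_iv\|_k\le C_k\|v\|_{2k+c'}.
\]
For $v\in C^2$, the cochain $v-\delta\tilde h_1v-\tilde h_2\delta v$ lies in $\ker\varpi$. Put
\[
hv=\tilde h_1v+J(v-\delta\tilde h_1v-\tilde h_2\delta v).
\]
Then $\delta hv=v$ for cocycles. By Lemma \ref{div}, $J$ loses only two derivatives. This proves (2).

For (3), let $\psi^{\circ n}$ be the $n$-th iterate of $\psi$, for $n\geq1$, and put $e=2^n$. Then $\psi^{\circ n}(w)=2^{e-1}w^e+\cdots$. Keep $a$ and $p$, and take $g=u'=0$ and $f=\psi^{\circ n}(x_1)$. The series
\[
f-\mu(\tau f,\tau f)=\psi^{\circ n}(x_1)-\psi^{\circ n}(\psi(x_2))
\]
is $p$ times an element of $\fm^{e-1}$. Since $\mu(p,u)=2pu(1+O(p,u))$, the formal implicit function theorem gives $u\in\fm^{e-1}$ solving (\ref{sys2}). The resulting homomorphisms $\pi^n$ agree with $\pi$ to an order tending to infinity. By Lemma \ref{conv}, $A_n=A_{\pi^n}$ converges to $A$.

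Finally, linearize (\ref{sys2}) at this solution, varying only $g$, $u'$ and the auxiliary unknowns:
\[
\dot g=\sin(2\tau f)\,\tau\dot g+\sin(2p)\,\dot u'.
\]
For $\dot g=\zeta(x_1)$ this can be solved for $\dot u'$ as soon as
\[
\zeta(\psi(w))=\sin(2\psi^{\circ n}(w))\,\zeta(w).
\]
Take $\zeta=w^e+\sum_{j>e}\zeta_jw^j$. Both sides then begin with $2^ew^{2e}$. For $j>e$, the coefficient of $w^{e+j}$ is $2^e\zeta_j$ plus earlier terms on the right, and involves only earlier terms on the left. So the $\zeta_j$ can be chosen recursively.

We obtain a cocycle $z$ for $\pi^n$ whose values annihilate $q$, and hence a class $(z,0)\in H^1(\widehat C)$. This cocycle vanishes on $\Lambda'$ and $b_a$, but not on $b_g$. No non-zero element of $W$ is fixed by $\Lambda'$ and $b_a$, so $z$ is not a coboundary. Thus $H^2(A_n;\ad)\ne0$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Estimates and flows}\label{est}

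We use the standard tools of \cite{H2} for sections of a vector bundle over a compact manifold. These are the interpolation inequality $\|v\|_k\le C\|v\|_0^{1-k/l}\|v\|_l^{k/l}$ and smoothing operators $S_\theta$, $\theta\ge1$, with
\[
\|S_\theta v\|_l\le C\theta^{l-k}\|v\|_k,\qquad\|v-S_\theta v\|_k\le C\theta^{k-l}\|v\|_l\qquad(k\le l).
\]
For $u\in C^1$, we denote by $e^{tu}$ the one-parameter group of vector bundle automorphisms whose action on cochains is generated by $[u,\cdot\,]$.

\begin{lemma}\label{flow}
If $\|u\|_1\le1$ and $|t|\le1$, then
\[
\|e^{tu}c\|_k\le C_k\bigl(\|c\|_k+\|u\|_{k+1}\|c\|_0\bigr).
\]
If $\sum_n\|u_n\|_k<\infty$ for all $k$, then $e^{u_n}\cdots e^{u_0}$ converges in $C^\infty$ to a vector bundle automorphism.
\end{lemma}

\begin{proof}
The family $c_t=e^{tu}c$ solves $\partial_tc_t=[u,c_t]$. This is a transport equation along the symbol of $u$, whose lower order coefficients are linear in the $1$-jet of $u$. Differentiate it $k$ times. By interpolation, all terms other than the transport term are bounded by $C(\|u\|_1\|c_t\|_k+\|u\|_{k+1}\|c_t\|_0)$. Now apply Gronwall's inequality, first for $k=0$.

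For the second claim, concatenating the flows gives the flow of a time-dependent linear vector field on $A$ whose $C^k$-norms are all integrable in time. By Gronwall's inequality again, this flow and its inverse converge in $C^\infty$.
\end{proof}

\subsection{Taylor series along a submanifold}\label{taylor}

Let $B\subset M$ and $q$ be as in Section \ref{sec-two}, and let $\xi$ be the fibre variable of $V$. For a formal section $s=\sum_js_j$ along $B$, with $s_j$ homogeneous of degree $j$ in $\xi$, put
\[
|s|_N=\max_{i+j\le N}\|s_j\|_{C^i(B)} .
\]
The Taylor series of a smooth section $v$ satisfies $|v|_N\le C\|v\|_N$.

\begin{lemma}\label{div}
A smooth function is divisible by $q$ if and only if its Taylor series along $B$ is. Moreover, $\|w\|_k\le C_k\|qw\|_{k+2}$.
\end{lemma}

\begin{proof}
In an orthonormal trivialization, $q=|\xi|^2$ and $|\partial^\beta q^{-1}|\le C|\xi|^{-2-|\beta|}$. So flat functions are divisible by $q$, and Borel's theorem gives the first claim.

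For the second, consider first one fibre. The Taylor polynomial of $qw$ of degree $k+1$ is divisible by $q$, and division is bounded on polynomials of bounded degree. The remainder divided by $q$ has $C^k$-norm at most $C\|qw\|_{k+2}$, by the bound on $q^{-1}$. Derivatives along $B$ commute with multiplication by $q$, so the general case follows.
\end{proof}

\begin{lemma}\label{lift}
Let $\hat h$ be a linear map between the formal sections of two vector bundles along $B$, with $|\hat hs|_N\le C_N|s|_{2N+c}$. Then $\hat h$ is induced by a linear map $\tilde h$ between smooth sections with $\|\tilde hv\|_k\le C_k\|v\|_{2k+c'}$.
\end{lemma}

\begin{proof}
Write $v=\sum_{n\ge0}v_n$, where $v_n$ is the dyadic spectral component of frequency about $2^n$ for a Laplacian on $M$. Then, for a fixed $c_0$,
\[
\|v_n\|_N\le C_N2^{n(N+c_0)}\|v_n\|_{L^2},\qquad\|v_n\|_{L^2}\le C_l2^{-nl}\|v\|_l .
\]
Let $s_{nj}$ be the part of degree $j$ of $\hat h$ applied to the Taylor series of $v_n$. With $\chi$ a cutoff function equal to $1$ near $0$, and constants $R_j\ge1$, put
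\[
\tilde hv=\sum_{n,j}\chi(R_j4^n|\xi|)\,s_{nj}.
\]
We have $\|s_{nj}\|_{C^i(B)}\le C_{ij}4^{n(i+j)}2^{n(c+c_0)}\|v_n\|_{L^2}$. Taking $r$ derivatives in $\xi$ on the support of the cutoff contributes a factor $(R_j4^n)^{r-j}$. So the term $(n,j)$ has $C^k$-norm at most
\[
C_{kj}R_j^{k-j}2^{n(2k+c+c_0)}\|v_n\|_{L^2}.
\]
Choose $R_j$ such that $C_{kj}R_j^{k-j}\le2^{-j}$ for all $k<j$. The series then converges in every $C^k$ and satisfies the stated bound. Its Taylor series is $\hat h$ of that of $v$, by continuity of $\hat h$.
\end{proof}

\end{document}
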